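\documentclass{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wtu}{\widetilde{U}}
\newcommand{\wtv}{\widetilde{V}}
\newcommand{\wtw}{\widetilde{W}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\tth}{\tilde{\theta}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\orb}{\mathrm{orb}}

\begin{document}

\title[Seifert fibrations of manifolds collapsing to an orbifold]{Seifert fibrations of manifolds collapsing to an orbifold with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

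\thanks{{\it Keywords:} Orbifold, collapsing, Seifert fibration, lower curvature bound}
\thanks{{\it 2020 Mathematics Subject Classification:} Primary 53C23; Secondary 53C20, 57R18.}


\begin{abstract}
Let $X$ be a closed Riemannian orbifold whose singular set has codimension at least three. We prove that a closed $n$-manifold with a given lower bound on sectional curvature is Seifert fibered over $X$ as soon as it is sufficiently Gromov--Hausdorff close to $X$. This extends Yamaguchi's fibration theorem, in all dimensions, to limits over which singular fibers must occur. The bound on the codimension is optimal, and when there are strata of codimension two we give a necessary and sufficient condition for the fibration to exist. The proof uses partially convex functions to move the two-skeleton of the manifold away from the singular set, and then transfers the orbifold charts of $X$ to the manifold as covering spaces.
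\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

When Riemannian manifolds with a common lower bound on sectional curvature converge in the Gromov--Hausdorff metric, one would like to recover their topology from the limit. If the dimension does not drop, Perelman's stability theorem says that they are eventually homeomorphic to the limit (see \cite{K2}). Proctor \cite{Pr} showed that for orbifolds with isolated singular points the stability homeomorphism also respects the orbifold charts, and Harvey \cite{H} extended the resulting finiteness theorem to arbitrary singularities.

If the dimension drops, the sequence is said to collapse, and the expected substitute for a homeomorphism is a fibration. In 1991 Yamaguchi proved that when the limit is a Riemannian manifold, the collapsing manifolds are fiber bundles over it \cite{Y1}. Later work has weakened the smoothness assumptions. Fujioka allowed isolated mild singularities in the limit \cite{Fj3}. Jiang and Yao \cite{JY}, following a partial result of Fujioka \cite{Fj2}, recently constructed fiber bundles for Alexandrov spaces collapsing to a limit with only weak singularities. For limits without proper extremal subsets, Perelman obtained the homotopy exact sequence of a fibration \cite{P2} (see also \cite{Fj1}). None of these results involves singular fibers. The general problem of finding a fibration structure over a singular limit is formulated in \cite[Problem 1.1]{Fj1}.

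The most basic limits over which singular fibers appear are orbifolds. Every closed Riemannian orbifold is a collapsed limit with curvature bounded below, as one sees by shrinking the fibers of its frame bundle. In that example the manifolds are Seifert fibered: over a chart $\wtu/\Gamma$ they have the form $(\wtu\times F)/\Gamma$. It is natural to ask whether every collapse to an orbifold looks like this. Under a two-sided curvature bound, singular fibers were described by Fukaya \cite{Fu1}, \cite{Fu2}; see also \cite{BT}. Under a lower bound alone, Seifert structures were found by Shioya and Yamaguchi for manifolds of dimension three \cite{SY} and by Yamaguchi in dimension four \cite{Y2}. To our knowledge the question has remained open in general dimensions. We prove the following.

\begin{theorem}\label{introtheorem}
Let $X$ be a closed Riemannian orbifold whose singular set has codimension at least three. For any $\kappa\in\R$, $n\in\mathbb{N}$ and $\tau>0$ there is $\ve>0$ with the following property. If $M$ is a closed Riemannian $n$-manifold with sectional curvature at least $\kappa$ and $d_{GH}(M,X)<\ve$, then there is a Seifert fibration $f:M\to X$. Moreover, $f$ is a $\tau$-Hausdorff approximation and a $\tau$-almost Riemannian submersion.
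\end{theorem}

The singular points need not be isolated, $X$ need not be a global quotient, and nothing is assumed about the covering spaces of $M$. The theorem has the following topological consequences.

\begin{corollary}\label{introcorollary}
Let $f:M\to X$ be as in Theorem~\ref{introtheorem}, with fiber $F$. Then every isotropy group of $X$ acts freely on $F$, we have $\chi(M)=\chi(F)\chi^{\orb}(X)$, and there is an exact sequence
\[
\cdots\to\pi_2^{\orb}(X)\to\pi_1(F)\to\pi_1(M)\to\pi_1^{\orb}(X)\to 1 .
\]
\end{corollary}

For example, the flat orbifold $T^k/\{\pm1\}$ has simply connected underlying space. Nevertheless, if $k\geq3$, the fundamental group of every $n$-manifold with curvature at least $\kappa$ that is sufficiently close to it maps onto $\mathbb{Z}^k\rtimes\mathbb{Z}_2$.

The same orbifolds show that the hypotheses are sharp. For $k=1$ and $k=2$, the space $T^k/\{\pm1\}$ with its square metric is an interval or a doubled square. Both are limits of smooth convex surfaces in $\R^3$, so the theorem fails in codimensions one and two. Foscolo constructed Ricci-flat metrics on the K3 surface that collapse to $T^3/\{\pm1\}$ \cite{Fo}, so sectional curvature cannot be replaced by Ricci curvature.

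In the convex surfaces approximating the doubled square, a small loop around a cone point bounds a small disk. Our second theorem says that, for orbifolds without strata of codimension one, this is the only obstruction. The precise condition is given in Definition~\ref{retains}: a loop that bounds a small disk in the manifold must wind around a stratum of codimension two a number of times divisible by the order of its isotropy group.

\begin{theorem}\label{introcriterion}
Let $X$ be a closed Riemannian orbifold whose singular set has codimension at least two. Let $M_j$ be closed Riemannian $n$-manifolds with sectional curvature at least $\kappa$, and let $\theta_j:M_j\to X$ be continuous $\ve_j$-Hausdorff approximations with $\ve_j\to0$. The following are equivalent.
\begin{enumerate}
\item[(a)] The sequence retains the isotropy of $X$ in codimension two.
\item[(b)] For large $j$ there are Seifert fibrations $f_j:M_j\to X$, and they can be chosen with $\sup d(f_j,\theta_j)\to0$.
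\end{enumerate}
When these hold, the $f_j$ can be taken to be $\tau_j$-almost Riemannian submersions with $\tau_j\to0$.
\end{theorem}

We make no claim about the structure of $M_j$ over strata of codimension one, or over strata of codimension two where (a) fails.

Our starting point is the method of \cite{Pr}. There, a strictly convex function is lifted from the limit to the sequence in order to control a neighborhood of a singular point. The orbifold structure is then recovered from covering spaces of the punctured neighborhood. We follow this plan without the stability theorem, which is unavailable under collapse. Away from the singular set, a chart of $X$ pulls back to a covering space of part of $M$, and the main task is to extend this covering across the part of $M$ lying over the singular set.

Strictly convex functions built from distance functions are due to Perelman \cite{P1}. Kapovitch \cite{K1} observed that under collapse their lifts remain convex in $\dim X$ directions, and used Morse theory to bound the homotopical dimension of small balls. For an isolated singular point, the index estimate in Section~\ref{convexfunctions} is essentially his. We use instead a saddle-shaped function along each stratum, which leads to a general position theorem for the whole singular set. The final construction of the fibration is a variant of Yamaguchi's \cite{Y1}.

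Section~\ref{background} fixes definitions and records the comparison and smoothing facts that we need. Section~\ref{convexfunctions} constructs the partially convex functions, and Section~\ref{generalposition} uses their gradient flows to move complexes away from the singular set. In Section~\ref{charts} we transfer the orbifold charts to the collapsing manifolds and show that the resulting covering spaces converge to the charts. Section~\ref{fibration} builds the fibration and completes the proofs.

\section{Background}\label{background}

Closed manifolds and orbifolds are assumed to be connected, and orbifolds are effective. We write $d_A$ for the distance function from a point or a set $A$, with $d_\emptyset=\infty$. A \emph{segment} is a minimizing unit speed geodesic.

\subsection{Riemannian orbifolds}\label{orbifolds}

For general background see \cite{ALR}. Throughout, $X$ is a closed Riemannian orbifold of dimension $k\geq1$. As in \cite{Pr}, a \emph{distinguished chart of radius $r$} about $x\in X$ is a triple $(\wtu,\Gamma,\pi)$ in which $\wtu$ is a strongly convex geodesic ball of radius $r$ with center $\tx$, the group $\Gamma$ is a finite group of isometries fixing $\tx$, and $\pi$ identifies $\wtu/\Gamma$ with $U=B(x,r)$. If the domain $V$ of a second distinguished chart is contained in $U$, then each component of $\pi^{-1}(V)$, together with its stabilizer, is isomorphic to the second chart.

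For $i\leq k-1$, let $S_i$ be the set of points $x$ for which the fixed space of $\Gamma$ in $T_{\tx}\wtu$ has dimension at most $i$. These sets are closed, and $S_i=\emptyset$ for $i<0$. The \emph{singular set} is $S=S_{k-1}$. It has \emph{codimension at least $c$} if $S=S_{k-c}$. Near a point $x\in S_i\setminus S_{i-1}$, the set $S_i$ is the image of the fixed set of $\Gamma$, a totally geodesic submanifold of $\wtu$ of dimension $i$. Over $U\setminus S$, the map $\pi$ is a principal $\Gamma$-covering.

The orthonormal frame bundle $\Fr(X)$ is a manifold with an $O(k)$-action. The orbifold homotopy groups $\pi_i^{\orb}(X)$ are the homotopy groups of $\Fr(X)\times_{O(k)}EO(k)$.

\subsection{Seifert fibrations}\label{seifert}

\begin{definition}
A continuous map $f$ from a closed manifold $M$ to $X$ is a \emph{Seifert fibration} with fiber a closed manifold $F$ if the following holds. About each $x\in X$ there are a distinguished chart $(\wtu,\Gamma,\pi)$, a free smooth action of $\Gamma$ on $F$, and a diffeomorphism
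\[
(\wtu\times F)/\Gamma\longrightarrow f^{-1}(U)
\]
under which $f$ becomes $[y,w]\mapsto\pi(y)$.

Suppose that $M$ is Riemannian, and give $\wtu\times F$ the metric pulled back from $M$. We call $f$ a \emph{$\tau$-almost Riemannian submersion} if the projections $\tilde f:\wtu\times F\to\wtu$ satisfy $\|d\tilde f\,(d\tilde f)^*-I\|<\tau$.
\end{definition}

The kernels of the differentials $d\tilde f$ define a subbundle $\mathcal V$ of $TM$, and $TM/\mathcal V$ inherits a metric from $X$. Let $P\to M$ be its orthonormal frame bundle. The differentials induce an $O(k)$-equivariant map
\begin{equation}\label{framemap}
P\longrightarrow \Fr(X).
\end{equation}
These constructions are independent of the charts, since this is clear over the dense set $X\setminus S$. Locally \eqref{framemap} is the projection $(\Fr(\wtu)\times F)/\Gamma\to\Fr(\wtu)/\Gamma$, so it is a fiber bundle with fiber $F$.

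\subsection{Convergence and distance functions}\label{convergence}

A map between metric spaces is an \emph{$\ve$-Hausdorff approximation} if it changes distances by less than $\ve$ and has $\ve$-dense image. From now on, $M_j$ is a sequence of closed Riemannian $n$-manifolds with sectional curvature at least $\kappa$, and $\theta_j:M_j\to X$ are $\ve_j$-Hausdorff approximations with $\ve_j\to0$. We may assume $\kappa\leq0$. Necessarily $n\geq k$.

We always take $\theta_j$ to be continuous. This is no restriction: embed the polyhedron $X$ in a Euclidean space, average a given approximation with a fine partition of unity on $M_j$, and compose with a neighborhood retraction onto $X$.

The symbol $o(1)$ denotes a quantity that tends to zero as $j\to\infty$, uniformly in the points under consideration, when all other choices are fixed. For $y\in X$, we write $\hat y$ for a point of $M_j$ with $d(\theta_j(\hat y),y)=o(1)$. For a compact set $A\subset X$, we write $\hat A$ for a finite subset of $M_j$ whose image has Hausdorff distance $o(1)$ from $A$. Then $d_{\hat A}=d_A\circ\theta_j+o(1)$.

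We use Toponogov's theorem in two ways. First, the angle between two segments is at least the corresponding comparison angle in curvature $\kappa$. Second, for every $r>0$ there is $C=C(\kappa,r)>0$ with the following property. If $A$ is closed, $d_A(m)\geq r/2$, and $\zeta$ is the initial direction of a shortest segment from $m$ to $A$, then
\begin{equation}\label{barrier}
d_A(\exp_m w)\leq d_A(m)-\langle\zeta,w\rangle+\tfrac{C}{2}|w|^2\qquad\text{for }|w|\leq r/4 .
\end{equation}
Both facts are local. They hold in an incomplete manifold for configurations in a ball whose tenfold enlargement has compact closure.

\subsection{Smoothing}\label{smoothing}

The Riemannian convolution of Greene and Wu replaces a function $u$ by
\[
m\longmapsto\int_{T_mM}u(\exp_m w)\,\phi_\eta(|w|)\,dw ,
\]
where $\phi_\eta$ is a smooth kernel of mass one supported in $|w|\leq\eta$. It commutes with local isometries. Suppose that near a compact set $u$ is $1$-Lipschitz and satisfies $\Hess u\leq C$ in the barrier sense. Given $\delta>0$, for all small $\eta$ the convolution is smooth on that set, is $\delta$-close to $u$, has gradient of length at most $1+\delta$, and has Hessian at most $C+\delta$ (\cite{GW1}, \cite{GW2}).

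We also need a smoothing that keeps track of a Hessian bound which varies discontinuously. For this we use Richberg's method of regularized maxima, as presented in \cite[Chapter I, \S5.E]{D}.

\begin{lemma}\label{smoothinglemma}
Let $g$ be continuous near a compact subset $K$ of a Riemannian manifold, and let $r_0>0$. Suppose that for each $m\in K$ there is a smooth function $g_m\leq g$ on $B(m,r_0)$ with $g_m(m)=g(m)$, and that these functions are uniformly bounded in $C^3$. For every $\eta>0$ there is a smooth function $G$ near $K$ with the following property. At each $y\in K$ we have $|G(y)-g(y)|<\eta$, and there are finitely many points $m_l\in K\cap B(y,\eta)$ and weights $w_l\geq0$ with sum one such that
\[
\Big|\nabla G(y)-\sum_l w_l\nabla g_{m_l}(m_l)\Big|<\eta,\qquad
\Hess G(y)\geq\sum_l w_l\Hess g_{m_l}(m_l)-\eta I .
\]
Here tensors at $m_l$ are moved to $y$ by parallel transport along the segment joining them.
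\end{lemma}

\begin{proof}
Put $g'_m=g_m-\frac{\eta}{10}d_m^2$. Choose a positive $t<\min\{1,\eta,r_0\}$ so small that, on $B(m,t)$, the gradient and Hessian of $g'_m$ differ by less than $\eta$ from the parallel translates of $\nabla g_m(m)$ and $\Hess g_m(m)$. Let $\sigma=\eta t^2/200$. Each $m\in K$ has a neighborhood in $B(m,t/2)$ on which $g'_m>g-\sigma$. Choose $m_1,\dots,m_p$ so that their neighborhoods cover $K$.

Let $\mathcal M:\R^p\to\R$ be the convolution of the maximum function with a smooth nonnegative kernel of mass one supported in $[-\sigma,\sigma]^p$. It is smooth and convex, it differs from the maximum by at most $\sigma$, and its partial derivatives are nonnegative with sum one. It does not depend on a variable as long as that variable stays more than $2\sigma$ below the maximum.

Set $G=\mathcal M(g'_{m_1},\dots,g'_{m_p})$, where $g'_{m_l}$ is replaced by a very negative constant outside $B(m_l,t)$. Where $d_{m_l}\geq t/2$ we have $g'_{m_l}\leq g-5\sigma$, so that entry plays no role there. Hence $G$ is smooth near $K$ and $|G-g|\leq2\sigma<\eta$. The remaining claims follow from the chain rule and the convexity of $\mathcal M$, with $w_l=\partial_l\mathcal M$.
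\end{proof}

\section{Partially convex functions along a stratum}\label{convexfunctions}

We construct a function on $M_j$ whose Hessian has as many positive directions as the codimension of a given stratum. These directions come from a packing argument.

\begin{lemma}\label{packing}
Let $c\geq2$, and let $\Gamma\subset O(c)$ be finite. There are $\omega\in(0,1)$ and points $\xi_1,\dots,\xi_N$ in $S^{c-1}/\Gamma$, at mutual distances at least $2\omega$, with the following property. If $\zeta_1,\dots,\zeta_N$ are unit vectors in a Euclidean space with pairwise angles greater than $\omega$, and $\Pi$ is a linear subspace of dimension $c-1$, then
\[
\sum_{\alpha=1}^N d(\zeta_\alpha,\Pi)^2\geq\sin^2(\omega/4).
\]
\end{lemma}

\begin{proof}
The space $S^{c-1}/\Gamma$ contains a $2\omega$-separated set with $N\geq C_1\omega^{-(c-1)}$ points. An $\omega/2$-separated set in $S^{c-2}$ has at most $C_2\omega^{-(c-2)}$ points. Here $C_1,C_2>0$ do not depend on $\omega$. Choose $\omega$ so small that the first bound exceeds the second. If every $\zeta_\alpha$ made an angle less than $\omega/4$ with $\Pi$, their normalized projections would be $N$ points of the unit sphere of $\Pi$ at mutual distances greater than $\omega/2$. This is impossible.
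\end{proof}

\begin{proposition}\label{function}
Let $x\in S_i\setminus S_{i-1}$, where $c=k-i\geq2$, and let $\rho>0$. There are numbers $0<R'<R/2<\rho/4$ and $\ve_0>0$ such that the following holds for each $\ve\in(0,\ve_0]$ and all sufficiently large $j$. Near the closed ball $\overline B=\overline B(\hat x,R)\subset M_j$ there are a continuous function $h$ and a Morse function $G$ such that:
\begin{enumerate}
\item $|h-d_{S_i}\circ\theta_j|<\ve/4$ on $\overline B$;
\item at every point of $\overline B$, the Hessian of $G$ is positive definite on a subspace of dimension $c$;
\item $h$ is strictly increasing along the integral curves of $\nabla G$ in $\overline B\cap\{h\geq\ve/4\}$;
\item $G(m)<G(m')$ whenever $d(\hat x,m)=R$, $h(m)\leq\ve/2$ and $\theta_j(m')\in B(x,R')$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first define a function on $X$, then lift and smooth it, and finally check the four properties.

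\emph{The function on $X$.} The isotropy group of $x$ acts on the $c$-dimensional normal space of its fixed set. Let $\omega$ and $\xi_1,\dots,\xi_N$ be given by Lemma~\ref{packing}. For small $r>0$, put
\[
a_\alpha=\exp_x(r\xi_\alpha),\qquad A=\{y\in\overline B(x,3r): d(y,S_i)=r\}.
\]
By the tubular neighborhood theorem in a chart about $x$, we can choose $r$ so that $x$ is the unique point of $S_i$ nearest to each $a_\alpha$, and so that
\begin{equation}\label{tube}
d_A=r-d_{S_i}\qquad\text{on }B(x,r).
\end{equation}
We also take $r$ so small that the comparison angles $\tilde\angle a_\alpha x a_\beta$ exceed $\omega$ for $\alpha\neq\beta$. Let $C=C(\kappa,r)$ be as in \eqref{barrier}, and define
\[
\Lambda=\frac{(2C+2)n}{\sin^2(\omega/4)},\qquad
\psi(t)=-\frac{t-r}{20N}+\frac{\Lambda}{2}(t-r)^2 .
\]
Choose a positive $R<\min\{\rho/2,r/10\}$ so small that $-\frac1{10N}<\psi'(t)<0$ for $|t-r|\leq4R$, and that $\tilde\angle a_\alpha y a_\beta>\omega$ for all $y\in\overline B(x,3R)$ and $\alpha\neq\beta$. On this ball let
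\[
g=-d_A+\sum_{\alpha=1}^N\psi(d_{a_\alpha}).
\]

On $S_i\cap\overline B(x,3R)$ we have $d_A=r$ and $d_{a_\alpha}\geq r$, with equality in the latter only at $x$. So the restriction of $g$ to this set has a strict maximum at $x$. By compactness there are $\mu,\ve_0>0$ and $0<R'<R/2$ such that
\begin{equation}\label{saddle}
\begin{aligned}
g&<g(x)-3\mu&&\text{on }\{d_x=R,\ d_{S_i}\leq\ve_0\},\\
g&>g(x)-\mu&&\text{on }\overline B(x,R').
\end{aligned}
\end{equation}

\emph{The lifted function.} Fix $\ve\in(0,\ve_0]$. On $M_j$ put
\[
h=r-d_{\hat A},\qquad \hat g=-d_{\hat A}+\sum_{\alpha=1}^N\psi(d_{\hat a_\alpha}).
\]
Let $K=\overline B(\hat x,2R)$, and let $j$ be large. For $m\in K$, let $\zeta_0$ be the direction of a shortest segment from $m$ to $\hat A$, and let $\zeta_\alpha$ be the direction of a segment from $m$ to $\hat a_\alpha$. The right side of \eqref{barrier} defines smooth functions $b_0\geq d_{\hat A}$ and $b_\alpha\geq d_{\hat a_\alpha}$ near $m$. Since $\psi$ is decreasing in the relevant range,
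\[
g_m=-b_0+\sum_{\alpha=1}^N\psi(b_\alpha)
\]
satisfies $g_m\leq\hat g$, with equality at $m$. For fixed $j$, this holds on balls of a uniform radius, and the $g_m$ are uniformly bounded in $C^3$. At $m$ we have
\begin{equation}\label{jets}
|\nabla g_m-\zeta_0|\leq\frac1{10},\qquad
\Hess g_m\geq-2CI+\Lambda\,\Omega_m,\qquad
\Omega_m=\sum_{\alpha=1}^N\zeta_\alpha\otimes\zeta_\alpha .
\end{equation}
Let $G$ be the smoothing of $\hat g$ given by Lemma~\ref{smoothinglemma}, with a small $\eta$ that may depend on $j$.

\emph{Properties (1) and (4).} The first follows from \eqref{tube}. The fourth follows from \eqref{saddle}, because $\hat g=g\circ\theta_j+o(1)$ and we may take $\eta<\mu/2$.

\emph{Property (2).} By Toponogov's theorem, $\zeta_1,\dots,\zeta_N$ have pairwise angles greater than $\omega$. By Lemma~\ref{packing}, the trace of $\Omega_m$ on the orthogonal complement of any $(c-1)$-dimensional subspace is at least $\sin^2(\omega/4)$. This property is preserved by parallel transport and by convex combinations. Thus at each point of $K$,
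\[
\Hess G\geq-(2C+\eta)I+\Lambda\Omega ,
\]
where $\Omega$ has the same trace property. Apply it to the span of eigenvectors for the $c-1$ largest eigenvalues of $\Omega$. It follows that the $c$-th largest eigenvalue is at least $\sin^2(\omega/4)/n$. For $\eta<1$, the choice of $\Lambda$ gives $\Hess G\geq I$ on a subspace of dimension $c$.

\emph{Property (3).} Let $y\in\overline B$ satisfy $h(y)\geq\ve/4$. Let $s\in S_i$ be a point nearest to $\theta_j(y)$, and let $a\in\hat A$ be any point nearest to $y$. Then
\[
d(y,a)=r-h(y),\qquad d(y,\hat s)=h(y)+o(1),\qquad d(\hat s,a)\geq r-o(1).
\]
The first two distances are bounded away from zero, so $\tilde\angle\hat s\,y\,a=\pi-o(1)$. Every shortest direction from $y$ to $\hat A$ is therefore almost opposite to a fixed direction from $y$ to $\hat s$. In particular, for large $j$, any two shortest directions from $y$ to $\hat A$ differ by less than $1/10$.

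Fix such a $j$. Limits of shortest directions are shortest directions, and $\overline B\cap\{h\geq\ve/4\}$ is compact. So for small $\eta$, every shortest direction to $\hat A$ at a point of $B(y,\eta)$ is, after parallel transport, within $1/5$ of any shortest direction $\zeta$ at $y$. By \eqref{jets} and Lemma~\ref{smoothinglemma},
\[
|\nabla G(y)-\zeta|\leq\tfrac15+\tfrac1{10}+\eta<\tfrac25 .
\]
By \eqref{barrier}, the lower right derivative of $h$ along $\nabla G$ at $y$ is at least $\langle\nabla G(y),\zeta\rangle$, which exceeds $1/2$. This proves (3).

All the estimates survive a sufficiently small $C^2$ perturbation of $G$, so we may take $G$ to be a Morse function.
\end{proof}

\section{General position with respect to the singular set}\label{generalposition}

A disk in $X$ cannot always be moved off the singular set, however large its codimension, because the complement of $S$ need not be locally simply connected near $S$. We now show that disks in $M_j$ obey the usual dimension count.

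\begin{lemma}\label{localpush}
Let $x$, $c$, $\rho$, $R'$ and $\ve_0$ be as in Proposition~\ref{function}, and let $\ve\in(0,\ve_0]$. For all sufficiently large $j$ the following holds. Suppose that $0\leq q\leq c-1$ and that $u:D^q\to M_j$ is a continuous map with
\[
\theta_ju(D^q)\subset B(x,R'),\qquad d_{S_i}\circ\theta_j\circ u\geq\ve\ \text{ on }\partial D^q .
\]
Then $u$ is homotopic relative to $\partial D^q$, within $\theta_j^{-1}(B(x,\rho))$, to a map $u'$ with $d_{S_i}\circ\theta_j\circ u'\geq\ve/4$.
\end{lemma}

\begin{proof}
Take $h$ and $G$ from Proposition~\ref{function}, and put $Y=\overline B\cap\{h\leq\ve/2\}$. Let $E$ be the compact set of points whose forward trajectory under $\nabla G$ remains in $Y$ for all time. Such a trajectory converges to one of the finitely many critical points of $G$ in $Y$. By property (2) and the stable manifold theorem, $E$ lies in a countable union of submanifolds of codimension at least $c$. By property (1), $u(\partial D^q)$ misses $Y$. Since $q<c$, a small homotopy relative to the boundary makes $u$ miss $E$ while keeping its image in the open set $\theta_j^{-1}(B(x,R'))$.

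Let $m\in u(D^q)\cap Y$. The trajectory of $m$ eventually leaves $Y$. As $G$ increases along it, property (4) prevents it from reaching the sphere $d_{\hat x}=R$ while it is in $Y$. It therefore reaches $\{h=\ve/2\}$ at a first time $T(m)$, inside the open ball. Put $T=0$ on the rest of $u(D^q)$. By property (3), trajectories cross this level strictly, so $T$ is continuous.

Flowing each $u(z)$ for time $T(u(z))$ gives a homotopy in $\overline B$, fixed on the boundary, to a map $u'$ with $h\circ u'\geq\ve/2$. Property (1) and the inequality $R<\rho/2$ finish the proof.
\end{proof}

For a subset of $M_j$, we call the diameter of its image under $\theta_j$ its \emph{size}.

\begin{theorem}\label{push}
Let $i\leq k-2$ and $\rho>0$. There is $\ve>0$ such that the following holds for all sufficiently large $j$. Every continuous map $u:K\to M_j$ from a finite simplicial complex with $\dim K<k-i$ is homotopic to a map $u'$ with $d_{S_i}\circ\theta_j\circ u'\geq\ve$, by a homotopy whose tracks have size less than $\rho$.
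\end{theorem}

\begin{proof}
We use induction on $i$. There is nothing to prove for $i<0$. Put $c=k-i$. By the inductive hypothesis, after a homotopy with tracks of size less than $\rho/2$, we may assume that $d_{S_{i-1}}\circ\theta_j\circ u\geq\ve_1$, where $\ve_1>0$ does not depend on $j$, $K$ or $u$. Let $L$ be the compact set $\{d_{S_{i-1}}\geq\ve_1/2\}$.

We first make Lemma~\ref{localpush} uniform over $L$. For every $\sigma>0$ there is $\sigma'\in(0,\sigma)$ such that, for each sufficiently small $\ve>0$ and all large $j$:
\begin{quote}
$(*)$ Let $q<c$. Suppose that a map $D^q\to\theta_j^{-1}(L)$ has image of size less than $\sigma'$ and sends the boundary into $\{d_{S_i}\circ\theta_j\geq\ve\}$. Then it is homotopic relative to the boundary to a map into $\{d_{S_i}\circ\theta_j\geq\ve/4\}$, by a homotopy whose image has size at most $\sigma$.
\end{quote}
Indeed, apply Lemma~\ref{localpush} at each $x\in L\cap S_i$ with $\sigma/2$ in place of $\rho$. Cover $L\cap S_i$ by finitely many of the balls $B(x,R'_x/2)$, and take $\sigma'$ smaller than their radii. If the image of the disk in $X$ meets one of these balls, it lies in the corresponding $B(x,R'_x)$ and the lemma applies. Otherwise it lies in a fixed compact set disjoint from $S_i$, and for small $\ve$ it need not be moved.

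Now choose positive numbers
\[
\sigma_{c-1}<\tfrac1{20}\min\{\rho,\ve_1\},\qquad \sigma_{q-1}=\sigma_q'/10\quad(q=c-1,\dots,0).
\]
Take $\ve$ small enough for $(*)$ with each of $\sigma_0,\dots,\sigma_{c-1}$. Subdivide $K$ so that the image of each simplex has size less than $\sigma_{-1}$. We construct the homotopy over successive skeleta so that, on each $q$-simplex $\Delta$, its image in $X$ stays within $2\sigma_q$ of $\theta_ju(\Delta)$ and its final map takes values in $\{d_{S_i}\circ\theta_j\geq4^{-q-1}\ve\}$.

Suppose that this has been done below dimension $q$. For a $q$-simplex $\Delta$, the homotopy is already defined on the $q$-disk $\Delta\times\{0\}\cup\partial\Delta\times[0,1]$. The image of this disk lies over $L$ and has size at most $\sigma_{-1}+4\sigma_{q-1}<\sigma_q'$. Applying $(*)$ with $4^{-q}\ve$ extends the homotopy over $\Delta\times[0,1]$. Its image in $X$ stays within $2\sigma_{q-1}+\sigma_q\leq2\sigma_q$ of $\theta_ju(\Delta)$, as required.

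The resulting tracks have size at most $5\sigma_{c-1}<\rho/2$, and the final map stays at distance at least $4^{-c}\ve$ from $S_i$. Only finitely many conditions on $j$ were used, and none depends on $K$ or $u$.
\end{proof}

Theorem~\ref{push} moves a two-dimensional complex off every stratum of codimension at least three. For the strata of codimension two we need a hypothesis.

\begin{definition}\label{retains}
Suppose that $S=S_{k-2}$. The sequence $(M_j,\theta_j)$ \emph{retains the isotropy of $X$ in codimension two} if each $x\in S_{k-2}\setminus S_{k-3}$ is the center of a distinguished chart $(\wtu,\Gamma,\pi)$ with the following property. For every $\ve>0$ and all sufficiently large $j$, if $\beta$ is a loop that is null-homotopic in $\theta_j^{-1}(U)$ and satisfies $d_S\circ\theta_j\circ\beta\geq\ve$, then $\theta_j\circ\beta$ lifts to a closed loop in $\wtu$.
\end{definition}

Here $\Gamma$ is a cyclic group of rotations, and the conclusion says that the winding number of $\theta_j\circ\beta$ about $S$ is divisible by $|\Gamma|$. The property passes to smaller charts about the same point. The condition is vacuous when $S$ has codimension at least three.

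Fix triangulations $T_j$ of $M_j$ whose simplices have diameter $o(1)$.

\begin{proposition}\label{skeleton}
Suppose that $S=S_{k-2}$ and that the sequence retains the isotropy of $X$ in codimension two. For large $j$ there are a subdivision $K_j$ of the two-skeleton of $T_j$ and a continuous map $u_j$ from the one-skeleton of $K_j$ to $X\setminus S$ such that:
\begin{enumerate}
\item $d(u_j,\theta_j)=o(1)$;
\item for each triangle $\Delta$ of $K_j$, the loop $u_j|_{\partial\Delta}$ lies in the domain of a distinguished chart of radius $o(1)$ and lifts to a closed loop in that chart.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\rho>0$. Apply Theorem~\ref{push} with $i=k-3$ to the inclusion of the two-skeleton. For large $j$ we obtain a map $v$ with $d(\theta_jv,\theta_j)<\rho$, such that $\theta_jv$ takes values in a fixed compact set $L\subset X\setminus S_{k-3}$.

Cover $L$ by the domains of finitely many distinguished charts of radius less than $\rho$, each of which either has trivial group or is as in Definition~\ref{retains}. Choose $\lambda\in(0,\rho)$ so that every ball of radius $2\lambda$ centered in $L$ lies in one of these domains. Let $K_j$ be a subdivision in which the image under $v$ of each simplex has size less than $\lambda$.

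Next apply Theorem~\ref{push} with $i=k-2$ to the restriction of $v$ to the one-skeleton of $K_j$. After a homotopy with tracks of size less than $\lambda$, we obtain a map $v'$ with $d_S\circ\theta_j\circ v'\geq\ve$, where $\ve>0$ does not depend on $j$. For each triangle $\Delta$, the loop $v'|_{\partial\Delta}$ bounds the disk formed by $v|_\Delta$ and this homotopy. That disk lies over one of the chosen domains. By Definition~\ref{retains}, for large $j$ the loop $\theta_jv'|_{\partial\Delta}$ lifts to a closed loop in the corresponding chart.

Put $u_j=\theta_jv'$, so that $d(u_j,\theta_j)<2\rho$. The proposition follows by letting $\rho$ tend to zero sufficiently slowly with $j$.
\end{proof}

\section{Orbifold charts on the collapsing manifolds}\label{charts}

In this section we assume the hypotheses of Proposition~\ref{skeleton} and fix the maps $u_j$. For each $m\in M_j$ we also fix a vertex $v(m)$ of the smallest simplex of $T_j$ containing $m$.

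Let $(\wtu,\Gamma,\pi)$ be a distinguished chart about $x$, and write its radius as $20r$. Let $W_j$ be the union of the closed simplices of $T_j$ that meet $\theta_j^{-1}(B(x,19r))$. For large $j$, the map $u_j$ sends the part of the one-skeleton of $K_j$ lying in $W_j$ into $U\setminus S$. Pulling back $\pi$ gives a principal $\Gamma$-covering of this graph, together with an equivariant continuous map $\tilde u_j$ from the covering space to $\wtu$.

For large $j$, the small charts that Proposition~\ref{skeleton} assigns to the triangles in $W_j$ all embed in $\wtu$. Hence the covering is trivial over the boundary of each such triangle, and it extends over the two-skeleton of $W_j$. The boundaries of the remaining simplices are simply connected, so it extends to a principal $\Gamma$-covering
\[
\wtw_j\longrightarrow W_j .
\]
The extension is unique up to a unique isomorphism.

For $a\in\wtw_j$ lying over $m$, let $\tilde v(a)$ be the lift of $v(m)$ in the smallest lifted simplex containing $a$. Define
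\[
\tth_j:\wtw_j\to\wtu,\qquad \tth_j(a)=\tilde u_j(\tilde v(a)).
\]
This map is $\Gamma$-equivariant, although it need not be continuous, and it satisfies $d(\pi\tth_j(a),\theta_j(m))=o(1)$. The part of $\wtw_j$ over the open set $\theta_j^{-1}(B(x,19r))$ is a Riemannian manifold with sectional curvature at least $\kappa$. We measure distances in its length metric.

\begin{proposition}\label{coversconverge}
Every point of $B(\tx,5r)$ lies within $o(1)$ of the image of $\tth_j$. Moreover,
\[
d(a,b)=d(\tth_j(a),\tth_j(b))+o(1)
\]
whenever $\tth_j(a)$ and $\tth_j(b)$ lie in $B(\tx,4r)$.
\end{proposition}

\begin{proof}
The first statement follows from equivariance and the corresponding property of $\theta_j$. For the second, it suffices to consider subsequences $a_j,b_j$ with $\tth_j(a_j)\to y$ and $\tth_j(b_j)\to y'$, and to prove that $d(a_j,b_j)\to d(y,y')$.

We first show that
\begin{equation}\label{lowerbound}
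d(y,y')\leq\liminf d(a_j,b_j)\qquad\text{if }y,y'\in B(\tx,5r).
\end{equation}
After passing to a subsequence, we may suppose that $a_j$ and $b_j$ are joined by unit speed paths $\beta_j$ whose lengths converge to the right side and are less than $10r$. These paths stay over $B(x,16r)$.

Consider a subpath of length at most a small fixed $\delta$. The simplices that it meets form a connected subcomplex. For large $j$, the image of the one-skeleton of this subcomplex under $\tilde u_j$ is a connected set lying over a ball of radius $2\delta$ in $X$. The preimage of that ball is a union of at most $|\Gamma|$ balls of radius $2\delta$. So the image of the subpath under $\tth_j$ has diameter at most $4|\Gamma|\delta$.

The Arzel\`a--Ascoli argument now shows that a subsequence of $\tth_j\circ\beta_j$ converges uniformly to a continuous path $\beta$ from $y$ to $y'$. The path $\pi\circ\beta$ is $1$-Lipschitz, because $\theta_j$ distorts distances by $o(1)$. For each $t_0$ and all $t$ sufficiently near $t_0$, the point of the orbit of $\beta(t_0)$ nearest to $\beta(t)$ is $\beta(t_0)$ itself. Thus
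\[
d(\beta(t),\beta(t_0))=d(\pi\beta(t),\pi\beta(t_0))\leq|t-t_0| .
\]
So $\beta$ is $1$-Lipschitz, and \eqref{lowerbound} follows.

For the opposite inequality, suppose first that $y,y'\in B(\tx,5r)$ satisfy $d(y,y')<d(\gamma y,y')$ for all $\gamma\neq1$. Segments of $M_j$ lift to the covering, so
\[
\min_{\gamma\in\Gamma}d(\gamma a_j,b_j)\longrightarrow d(\pi y,\pi y')=d(y,y').
\]
By \eqref{lowerbound}, the minimum is attained at $\gamma=1$ for large $j$. Hence $d(a_j,b_j)\to d(y,y')$ in this case.

Next let $y,y'\in B(\tx,5r)$ be any two points with trivial isotropy, and let $\delta>0$. The singular set has codimension at least two, so they are joined in $B(\tx,5r)$ by a path of length less than $d(y,y')+\delta$ that avoids it. Subdivide this path so finely that consecutive points satisfy the condition of the preceding paragraph. By the first statement, each division point is a limit of points in the images of the $\tth_j$. Adding the distances gives $\limsup d(a_j,b_j)\leq d(y,y')+\delta$.

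Finally, let $y,y'\in\overline B(\tx,4r)$ be arbitrary. Choose a nonsingular point $z\in X$ with $d(z,\pi y)<\delta$, and lift a segment of $M_j$ from the projection of $a_j$ to $\hat z$. This gives $a_j'$ with $d(a_j,a_j')<\delta$ for large $j$. Along a subsequence, $\tth_j(a'_j)$ converges to a point of $\pi^{-1}(z)$, which is within $\delta$ of $y$ by \eqref{lowerbound}. Treat $b_j$ in the same way, apply the previous case, and let $\delta\to0$.
\end{proof}

The construction is compatible with a change of chart. Suppose that $(\wtv,\Gamma_V,\pi_V)$ is a distinguished chart with $V\subset B(x,3r)$, and identify $\wtv$ with a component of $\pi^{-1}(V)$. Then $\pi^{-1}(V)=\Gamma\times_{\Gamma_V}\wtv$. By uniqueness of the extension from the one-skeleton, the coverings associated with the two charts satisfy
\begin{equation}\label{compatibility}
\wtw_j\big|_{W^V_j}=\Gamma\times_{\Gamma_V}\wtw^V_j ,
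\end{equation}
and the two maps $\tth_j$ agree on $\wtw_j^V$.

\section{The Seifert fibration}\label{fibration}

We now replace the maps $\tth_j$ by equivariant submersions, using a formula that does not depend on the chart.

\begin{theorem}\label{maintheorem}
Suppose that the singular set of $X$ has codimension at least two and that $(M_j,\theta_j)$ retains the isotropy of $X$ in codimension two. Then for large $j$ there are Seifert fibrations $f_j:M_j\to X$ that are $o(1)$-almost Riemannian submersions and satisfy $d(f_j,\theta_j)=o(1)$.
\end{theorem}

\begin{proof}
Call $B(x,r)$ the \emph{core} of a distinguished chart of radius $20r$ about $x$. Choose a finite family $\mathcal A$ of such charts whose cores cover $X$. Then choose a second finite family $\mathcal B$ whose cores cover $X$, with domains so small that any one meeting the ball $B(x,2r)$ of a chart in $\mathcal A$ is contained in $B(x,3r)$. Apply Section~\ref{charts} to all these charts.

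Fix $s>0$, much smaller than all their core radii, and a finite $s/10$-dense set $Z\subset X\setminus S$. For each point of $Z$, choose a vertex of $T_j$ whose image under $\theta_j$ is within $o(1)$ of it. Fix also a smooth function $\varphi\geq0$ that is supported in $(s/2,2s)$ and positive on $[3s/4,5s/4]$.

\emph{Step 1: the local maps.} Work in one of the chosen charts, and let $z$ range over $\pi^{-1}(Z)\cap B(\tx,4r)$. Since $z$ has trivial isotropy, for large $j$ exactly one lift $p_z\in\wtw_j$ of the corresponding vertex has $\tth_j(p_z)$ close to $z$. Let $\ell_z$ be the Riemannian convolution of $d_{p_z}$. We use the same kernel for all charts and all $z$, with radius tending to zero as $j\to\infty$. By Section~\ref{smoothing} and Proposition~\ref{coversconverge}, it can be chosen so that
\begin{equation}\label{ell}
\ell_z=d_z\circ\tth_j+o(1),\qquad|\nabla\ell_z|\leq1+o(1),\qquad\Hess\ell_z\leq C'
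\end{equation}
at points $m$ with $\tth_j(m)\in B(\tx,3r)$ and $s/4\leq d_z(\tth_j(m))\leq3s$. Here $C'$ does not depend on $j$.

For $m\in\wtw_j$ lying over $\theta_j^{-1}(B(x,2r))$ and $y\in\wtu$ near $\tth_j(m)$, define
\[
\Phi(m,y)=\sum_z\varphi(d_z(y))\,\big(\ell_z(m)-d_z(y)\big)\,\nabla d_z(y)\ \in T_y\wtu ,
\]
and put
\[
Q(y)=\sum_z\varphi(d_z(y))\,\nabla d_z(y)\otimes\nabla d_z(y).
\]
The operator $Q(y)$ is positive definite. Indeed, for any unit vector $e$ at $y$, some $z$ lies within $s/10$ of $\exp_y(se)$. For this $z$ we have $\varphi(d_z(y))>0$ and, as $s$ is small, $\langle\nabla d_z(y),e\rangle<0$.

Put $y_0=\tth_j(m)$. If each $\ell_z(m)$ is replaced by $d_z(y_0)$, the vector field $\Phi(m,\cdot)$ vanishes at $y_0$ and has covariant derivative $-Q(y_0)$ there. By \eqref{ell}, the implicit function theorem and compactness, there is a fixed $\delta\in(0,s/10)$ such that, for large $j$, the field $\Phi(m,\cdot)$ has exactly one zero in $B(y_0,\delta)$. Call it $\tilde f_j(m)$. Then
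\begin{equation}\label{close}
d(\tilde f_j,\tth_j)=o(1).
\end{equation}
Uniqueness implies that $\tilde f_j$ is $\Gamma$-equivariant. Together with Proposition~\ref{coversconverge}, it also implies that $\tilde f_j$ agrees near each point with the smooth local solution given by the implicit function theorem. So $\tilde f_j$ is smooth.

\emph{Step 2: the local maps agree.} Each $\tilde f_j$ descends to a map from $\theta_j^{-1}(B(x,2r))$ to $X$. The equation defining $\tilde f_j(m)$ involves only points within distance $3s$ of $m$ and of $\tth_j(m)$. By \eqref{compatibility}, and because convolution commutes with local isometries, the map defined by a chart in $\mathcal A$ agrees with the map defined by a chart in $\mathcal B$ wherever both are defined. The domains of the latter cover $M_j$. So all the local maps fit together to give a continuous map $f_j:M_j\to X$, and $d(f_j,\theta_j)=o(1)$.

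\emph{Step 3: the local maps are almost Riemannian submersions.} We claim that for $y=\tilde f_j(m)$, and all $z,z'$ contributing to $\Phi(m,y)$,
\begin{equation}\label{gram}
\langle\nabla\ell_z,\nabla\ell_{z'}\rangle(m)=\langle\nabla d_z,\nabla d_{z'}\rangle(y)+o(1).
\end{equation}
Let $e=\nabla d_{z'}(y)$, and fix a small $t>0$. By Proposition~\ref{coversconverge}, there are points $m^\pm$ whose images under $\tth_j$ are within $o(1)$ of $\exp_y(\pm te)$, and
\[
d(m,m^\pm)=t+o(1),\qquad d(m^+,m^-)=2t+o(1).
\]
Let $\xi^\pm$ be the directions of segments from $m$ to $m^\pm$. Toponogov's theorem gives $|\xi^++\xi^-|=o(1)$. The Hessian bound in \eqref{ell}, applied along these segments, gives
\[
\langle\nabla\ell_z,\xi^\pm\rangle\geq\pm\langle\nabla d_z(y),e\rangle-O(t)-o(1),
\]
where the constant in $O(t)$ does not depend on $j$. The two inequalities together yield
\[
\langle\nabla\ell_z,\xi^+\rangle=\langle\nabla d_z(y),e\rangle+O(t)+o(1).
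\]
Taking $z=z'$ and using $|\nabla\ell_{z'}|\leq1+o(1)$, we find $|\xi^+-\nabla\ell_{z'}|=O(\sqrt t)+o(1)$. Since $t$ is arbitrary, \eqref{gram} follows.

Now differentiate $\Phi(m,\tilde f_j(m))=0$. All the factors $\ell_z(m)-d_z(y)$ are $o(1)$, so
\[
(Q(y)+o(1))\,d\tilde f_j=J,\qquad\text{where}\quad
J=\sum_z\varphi(d_z(y))\,\nabla d_z(y)\otimes d\ell_z .
\]
By \eqref{gram}, $JJ^*=Q(y)^2+o(1)$. Therefore $d\tilde f_j\,(d\tilde f_j)^*=I+o(1)$.

\emph{Step 4: local triviality.} For large $j$, the set $f_j^{-1}(B(x,3r/2))$ lies in $\theta_j^{-1}(B(x,2r))$. As $M_j$ is compact and $\Gamma$ is finite, $\tilde f_j$ is a proper submersion over $B(\tx,3r/2)$. By Ehresmann's theorem it is a trivial bundle over this ball.

Its fiber is connected. To see this, take two points of $\tilde f_j^{-1}(\tx)$. By \eqref{close} and Proposition~\ref{coversconverge}, they are joined by a path of length $o(1)$. This path lies in the trivial bundle, and so projects to a path in the fiber.

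Let $y\in B(\tx,r)$, let $\Gamma_y$ be its stabilizer, and put $F=\tilde f_j^{-1}(y)$. Choose a small ball $\wtv$ about $y$ that is a distinguished chart with group $\Gamma_y$, and let $V=\pi(\wtv)$. Lift the radial geodesics of $\wtv$ to curves orthogonal to the fibers. This gives a diffeomorphism
\[
\wtv\times F\longrightarrow\tilde f_j^{-1}(\wtv)
\]
over $\wtv$. It is $\Gamma_y$-equivariant, because $\Gamma$ acts by isometries on both spaces. The action on $F$ is free, being the restriction of an action by covering transformations. Passing to the quotient identifies $f_j^{-1}(V)$ with $(\wtv\times F)/\Gamma_y$.

The cores cover the connected space $X$, and the diffeomorphism type of $F$ is locally constant. Thus $f_j$ is a Seifert fibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introtheorem}]
If the theorem failed, there would be a sequence $M_j$ converging to $X$ in which no term admits a map with the stated properties. Choose continuous approximations $\theta_j$ as in Section~\ref{convergence}. There are no strata of codimension two, so Theorem~\ref{maintheorem} applies and gives a contradiction.
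\end{proof}

\begin{proof}[Proof of Theorem~\ref{introcriterion}]
Theorem~\ref{maintheorem} shows that (a) implies (b), together with the final assertion. Suppose that (b) holds, and let $(\wtu,\Gamma,\pi)$ be a distinguished chart about a point of $S_{k-2}\setminus S_{k-3}$. Pull back the covering $\Fr(\wtu)\to\Fr(X)|_U$ by the map \eqref{framemap} for $f_j$, and divide by $O(k)$. This gives a $\Gamma$-covering of $f_j^{-1}(U)$ with an equivariant map to $\wtu$ that lifts $f_j$.

Let $U'$ be a smaller concentric ball, and fix $\ve>0$. For large $j$ we have $\theta_j^{-1}(U')\subset f_j^{-1}(U)$. So if $\beta$ is null-homotopic in $\theta_j^{-1}(U')$, then $f_j\circ\beta$ lifts to a closed loop in $\wtu$. If also $d_S\circ\theta_j\circ\beta\geq\ve$, then $f_j\circ\beta$ and $\theta_j\circ\beta$ are homotopic in $U\setminus S$, provided that $j$ is large in terms of $\ve$. Hence $\theta_j\circ\beta$ lifts to a closed loop as well, which proves (a).
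\end{proof}

\begin{proof}[Proof of Corollary~\ref{introcorollary}]
The free actions are part of the definition of a Seifert fibration. From \eqref{framemap} we obtain a fiber bundle
\[
P\times_{O(k)}EO(k)\longrightarrow\Fr(X)\times_{O(k)}EO(k)
\]
with fiber $F$. Its total space is homotopy equivalent to $M$, because $O(k)$ acts freely on $P$ with quotient $M$. As $F$ is connected, its homotopy sequence is the one claimed.

Finally, triangulate $X$ so that the isotropy group $\Gamma_\Delta$ is constant along each open simplex $\Delta$. Over $\Delta$, the map $f$ is a trivial bundle with fiber $F/\Gamma_\Delta$. Additivity of the Euler characteristic with compact supports gives
\[
\chi(M)=\sum_\Delta(-1)^{\dim\Delta}\frac{\chi(F)}{|\Gamma_\Delta|}=\chi(F)\,\chi^{\orb}(X).\qedhere
\]
\end{proof}

\begin{thebibliography}{GW2}

\bibitem[ALR]{ALR} A. Adem, J. Leida, and Y. Ruan, \emph{Orbifolds and stringy topology}, Cambridge Tracts in Mathematics 171, Cambridge University Press, 2007.

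\bibitem[BT]{BT} O. Baues and W. Tuschmann, \emph{Seifert fiberings and collapsing of infrasolv spaces}, arXiv:1209.2450.

\bibitem[D]{D} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, Institut Fourier, 2012.

\bibitem[Fo]{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019), 79--120.

\bibitem[Fj1]{Fj1} T. Fujioka, \emph{Application of good coverings to collapsing Alexandrov spaces}, Pacific J. Math. 316 (2022); arXiv:2010.02520.

\bibitem[Fj2]{Fj2} T. Fujioka, \emph{A fibration theorem for collapsing sequences of Alexandrov spaces}, J. Topol. Anal. 15 (2023); arXiv:1905.05484.

\bibitem[Fj3]{Fj3} T. Fujioka, \emph{Collapsing to Alexandrov spaces with isolated mild singularities}, Differential Geom. Appl. 86 (2023).

\bibitem[Fu1]{Fu1} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988), 1--21.

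\bibitem[Fu2]{Fu2} K. Fukaya, \emph{Hausdorff convergence of Riemannian manifolds and its applications}, Adv. Stud. Pure Math. 18-I (1990), 143--238.

\bibitem[GW1]{GW1} R. E. Greene and H. Wu, \emph{$C^\infty$ convex functions and manifolds of positive curvature}, Acta Math. 137 (1976), 209--245.

\bibitem[GW2]{GW2} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 47--84.

\bibitem[H]{H} J. Harvey, \emph{Equivariant Alexandrov geometry and orbifold finiteness}, J. Geom. Anal. 26 (2016); arXiv:1401.0531.

\bibitem[JY]{JY} Y. Jiang and X. Yao, \emph{Fiber bundle theorems for collapsing Alexandrov spaces}, arXiv:2612.03920.

\bibitem[K1]{K1} V. Kapovitch, \emph{Restrictions on collapsing with a lower sectional curvature bound}, Math. Z. 249 (2005); arXiv:math/0110087.

\bibitem[K2]{K2} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007), 103--136.

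\bibitem[P1]{P1} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994), 205--213.

\bibitem[P2]{P2} G. Perelman, \emph{Collapsing with no proper extremal subsets}, Comparison geometry, MSRI Publ. 30 (1997), 149--155.

\bibitem[Pr]{Pr} E. Proctor, \emph{Orbifold homeomorphism finiteness based on geometric constraints}, Ann. Global Anal. Geom. 41 (2012); arXiv:1106.2724.

\bibitem[SY]{SY} T. Shioya and T. Yamaguchi, \emph{Collapsing three-manifolds under a lower curvature bound}, J. Differential Geom. 56 (2000), 1--66.

\bibitem[Y1]{Y1} T. Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. (2) 133 (1991), 317--357.

\bibitem[Y2]{Y2} T. Yamaguchi, \emph{Collapsing 4-manifolds under a lower curvature bound}, arXiv:1205.0323.

\end{thebibliography}

\end{document}
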